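\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\C}{{\mathbf C}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\F}{{\mathbf F}}
\newcommand{\Fbar}{\overline{\mathbf F}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gv}{\check{\mathfrak{g}}}
\newcommand{\gh}{\widehat{\mathfrak{g}}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fb}{\mathfrak{b}}
\renewcommand{\d}{\mathrm{d}}

\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\HC}{HC}

\newtheorem{prop}{Proposition}[section]
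\newtheorem{rk}[prop]{Remark}
\newtheorem{clm}[prop]{Claim}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{construct}{Construction}

\title{The quantization of irregular Hitchin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We quantize the Hitchin system with arbitrary irregular singularities, for every semi-simple Lie algebra, and show that its spectrum consists precisely of the opers having the same irregular classes as the Higgs fields. Locally, we determine the annihilator in the Feigin--Frenkel centre of a module induced from a character of Yu type. Ramification, several slopes and repeated eigenvalues are all allowed.
\end{abstract}

\maketitle

\section{Introduction}

The commuting Hamiltonians of the Hitchin system are the coefficients of the spectral curve \cite{BNR}. If the Higgs field has irregular singularities, the spectral curves that occur are those whose branches have prescribed polar parts. Szab\'o \cite{Sz}, following an outline of Kontsevich and Soibelman \cite{KS}, expressed this condition by iterated blow-ups of a ruled surface; see also \cite{DDP}, \cite{LL}. Beilinson and Drinfeld \cite{BD} quantized the Hitchin system without poles. In their work the Hamiltonians become commuting differential operators, and spectral curves are replaced by opers for the Langlands dual Lie algebra.

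It is natural to ask which opers replace the irregular spectral curves. The geometric Langlands philosophy predicts that they are the opers whose exponential factors are given by the polar parts of the branches. The difficulty is that the quantum Hamiltonians differ from the classical ones by correction terms which are not known in general, and that symbol computations only control the leading part of the singularity. The prediction has been studied in a number of cases. Feigin, Frenkel and Toledano Laredo \cite{FFT} treated irregular Gaudin models, using Wakimoto modules for unramified polar parts. Chen and Kamgarpour \cite{CK} compared depth with slope. Zhu \cite{Zhu} treated the simple supercuspidal case, and Chen and Yi \cite{CY} the epipelagic case. Yi \cite{Yi} formulated a conjecture of this kind for the supercuspidal data of Yu \cite{Yu}, and proved it for toral data, which correspond to connections with a single slope.

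We prove the prediction for all irregular classes.

\begin{thm}\label{thm:main}
Let $G$ be a complex semi-simple group of adjoint type, with Lie algebra $\g$.
\begin{enumerate}
\item Every irregular class $\Theta$ is the class of a level structure $(\fk,\psi)$ in $\g((t))$. For any such level structure, the annihilator of the module induced from $\psi$, in the centre of the affine algebra at the critical level, is the ideal of all functions vanishing on the opers of class $\Theta$.
\item Let $X$ be a smooth connected projective curve with level structures of arbitrary classes $\Theta_1,\ldots,\Theta_n$ at points $p_1,\ldots,p_n$, where $n\geq1$. An oper on $X\setminus\{p_1,\ldots,p_n\}$ belongs to the spectrum of the corresponding quantum Hitchin system if and only if it has class $\Theta_i$ at $p_i$ for all $i$. These opers form an affine algebraic set of the same dimension as the base of the classical system.
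\end{enumerate}
\end{thm}

Here an oper belongs to the spectrum if the system of eigenvalue equations that it defines is a non-zero $\D$-module. Precise statements are Theorems \ref{thm:global} and \ref{thm:local}. As in the Poisson moduli spaces of \cite{Sz}, the residues are left free; see Remark \ref{rk:final}.

The proof is by reduction modulo $p$. In characteristic $p$ an oper has a spectral curve of its own, namely that of its $p$-curvature, and the quantum and classical Hamiltonians are related by an exact identity. This idea is due to Bezrukavnikov, Braverman and Travkin \cite{BB}, \cite{BT} in the case without poles. The study of complex $\D$-modules through their reductions is also advocated in \cite{Kon}. We prove a local form of the identity, valid for poles of any order. We then show that as $p\to\infty$ the spectral curves of the $p$-curvature converge to a curve with the irregular class of the oper.

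Section \ref{sec:notation} fixes notation and constructs the level structures. Section \ref{sec:char-p} proves the identity in characteristic $p$ (Proposition \ref{prop:identity}). Section \ref{sec:char-0} passes to characteristic $0$ and shows that only opers of the expected class can occur. Section \ref{sec:spectrum} shows that all of them do.

\section{Irregular classes, opers and level structures}\label{sec:notation}

Let $\h\subset\g$ be a Cartan subalgebra, $\ell$ its dimension and $W$ the Weyl group. Let $\gv$ be the Langlands dual Lie algebra and $\check G$ its adjoint group. The Killing form $(\cdot,\cdot)$ identifies $\g$ with $\g^*$, and $\h$ with the Cartan subalgebra $\h^*$ of $\gv$. Invariant polynomials on $\g$, $\h$ and $\gv$ are thereby identified. Fix Chevalley bases. Let $f\in\gv$ be the sum of the negative simple root vectors and
$$
 \{f+v_1e_1+\cdots+v_\ell e_\ell\}\subset\gv
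$$
the Kostant slice, with rational homogeneous $e_j$. Denote by $P_j$ the invariant polynomial which restricts to $v_j$ on the slice, and by $d_j$ its degree.

All these objects are defined over $R_0=\Z[1/m]$ for a suitable $m$. We assume that $|W|$ is invertible in $R_0$, that the Killing forms are unimodular and that the $P_j$ generate the invariants over $R_0$. We will enlarge $m$ finitely many more times. The letter $k$ denotes an algebraically closed field in which $m$ is invertible.

\subsection{Irregular classes}

Let $\mathbf O$ be the valuation ring of an algebraic closure of $k((t))$. An \emph{irregular type} is an element
$$
 A\in s^{-1}\h[s^{-1}],\qquad s^b=t,
$$
where $b$ is invertible in $k$. We say that $a=(a_1,\ldots,a_\ell)\in k((t))^\ell$ \emph{has type $A$} if
\begin{equation}\label{eq:type}
 t^{d_j}a_j=P_j(y)\quad(1\leq j\leq\ell)\qquad\text{for some }y\in A+\h(\mathbf O).
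\end{equation}
In characteristic $0$ every $a$ has a type, by Puiseux's theorem. Its orbit $\Theta=WA$ is uniquely determined, and is stable under multiplication of $s$ by $b$-th roots of unity. An orbit with this stability property is called an \emph{irregular class}. The class of a local Higgs field $\varphi(t)\d t$ is the class of $(P_j(\varphi))_j$. In type $A_{r-1}$, condition \eqref{eq:type} is the condition on the spectral curve encoded by the blow-ups of \cite{KS}, \cite{Sz}.

For $N\geq1$ put $B^N=\prod_j t^{-d_jN}k[[t]]$.

\begin{clm}\label{clm:equations}
The elements of $B^N$ of type $A$ are defined by finitely many polynomial equations over $R_0$ in the coefficients of $a$ and $A$. The equations depend only on $N$, $b$ and the pole orders of $A$ and of the elements $wA-A$.
\end{clm}

\begin{proof}
Let $\|\cdot\|$ be the $t$-adic maximum norm on $\h$ for an $R_0$-basis. Among the solutions $y$ of $P_j(y)=t^{d_j}a_j$ choose one closest to $A$. Then $\|y-wA\|\geq\|A-wA\|$ for all $w$, by the ultrametric inequality. It follows that
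\begin{equation}\label{eq:norms}
 \prod_{w\in W}\max(1,\|y-wA\|)\leq\prod_{w\in W}\max(1,\|A-wA\|)
\end{equation}
holds if and only if $\|y-A\|\leq1$. The left side of \eqref{eq:norms} is the Gauss norm of the polynomial $\prod_w(u_0+(u,y-wA))$ in indeterminates $u_0,u$. Its coefficients are $W$-invariant in $y$, so they are polynomials in $A$ and the $t^{d_j}a_j$. Thus \eqref{eq:norms} says that finitely many of their Laurent coefficients vanish.
\end{proof}

\subsection{Opers}

An oper on the punctured disc is a connection
\begin{equation}\label{eq:oper}
 \d+\Big(f+\sum_j v_j(t)e_j\Big)\d t,\qquad v=(v_1,\ldots,v_\ell)\in k((t))^\ell .
\end{equation}
The opers with $v_j\in t^{-d_jN}k[[t]]$ form an affine scheme $\Op^N$, whose coordinate ring is the polynomial ring on the Laurent coefficients of the $v_j$. A connection \emph{has type $A$} if it is equivalent under $\check G(k((s)))$ to
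\begin{equation}\label{eq:normal-form}
 \d+(A+C)\frac{\d t}{t},\qquad C\in\gv[[s]].
\end{equation}

\begin{clm}\label{clm:splitting}
In \eqref{eq:normal-form} we may assume that $C$ takes values in the centralizer $\check\fl$ of the coefficients of $A$.
\end{clm}

\begin{proof}
Suppose that the components of $C$ along the roots $\alpha$ with $\alpha(A)\neq0$ vanish to order $e\geq0$. Write them as $[A,x_\alpha]$, where the root vectors $x_\alpha$ vanish to order at least $e+1$. The gauge transformation $\prod_\alpha\exp(x_\alpha)$ removes these components and creates only terms of order greater than $e$. The iteration converges.
\end{proof}

In characteristic $0$ every connection has a type, unique up to $W$ \cite{BV}, and hence an irregular class. Moreover, in characteristic $0$ the subgroup $\check G(k[s,s^{-1}])$ is dense in $\check G(k((s)))$, because the latter is generated by root subgroups and cocharacters. The form \eqref{eq:normal-form} is preserved by gauge transformations close to $1$, so it can be reached by a Laurent polynomial gauge transformation.

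Over $\C$, let $\Op^N_\Theta\subset\Op^N$ be the set of scheme-theoretic points whose associated geometric point has class $\Theta$.

\begin{clm}\label{clm:constructible}
The set $\Op^N_\Theta$ is defined by a constructible condition on finitely many coefficients.
\end{clm}

\begin{proof}
Fix $b$, and bound the degrees in $s^{\pm1}$ of a gauge transformation and of a type $A'$. The opers which can be brought to the form \eqref{eq:normal-form} within these bounds are defined by a constructible condition on finitely many coefficients, by Chevalley's theorem. So are those for which in addition $A'\in\Theta$. The sets of the first kind cover $\Op^N$. Finitely many of them suffice, since the constructible topology of an affine scheme is compact.
\end{proof}

\subsection{Level structures}

We pair $\g((t))\d t$ with $\g((t))$ by $\langle\varphi,x\rangle=\res(\varphi,x)$. Let $\mathfrak i^+\subset\g[[t]]$ be the pro-nilpotent radical of the standard Iwahori subalgebra. Let $\fk\subset\mathfrak i^+$ be an open subalgebra and $\psi:\fk\to\C$ a continuous Lie algebra character. Set
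$$
 \mathcal C=\{\varphi\in\g((t))\d t:\ \langle\varphi,x\rangle=\psi(x)\text{ for all }x\in\fk\}.
$$
We call $(\fk,\psi)$ a \emph{level structure of class $\Theta$} if
\begin{enumerate}
\item[(L1)] every element of $\mathcal C$ has class $\Theta$, and
\item[(L2)] every regular element of $\g((t))\d t$ of class $\Theta$ is conjugate into $\mathcal C$ under $G(\C((t)))$.
\end{enumerate}
Regular means that the centralizer over $\C((t))$ has dimension $\ell$. The following is a Lie algebra version of the construction in \cite{Yu}.

\begin{construct}\label{constr:level}
Let $A\in\Theta$ and let $\zeta$ be a primitive $b$-th root of unity.
\begin{enumerate}
\item Let $\fl\subset\g$ be the centralizer of the coefficients of $A$, with Weyl group $W_\fl$. For $r>0$ let $\fm_r$ be the sum of the root spaces for which $\alpha(A)$ has a pole of order exactly $r$ in $s$. Choose the positive roots so that $\fl$ is a standard Levi subalgebra.
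\item Choose $w\in W$ with $A(\zeta s)=wA(s)$. It preserves $\fl$ and each $\fm_r$. After changing it by an element of $W_\fl$, it permutes the simple roots of $\fl$. Its Tits lift $\theta\in G$ has finite order and preserves the pinning of $\fl$ \cite[9.3.5]{Spr}. Enlarge $b$ so that $\theta^b=1$.
\item Put $\g_\theta=\{x\in\g((s)):x(\zeta s)=\Ad_\theta x(s)\}$. This algebra contains $A$, and carries the pairing given by the constant term of $(x,y)$. We write $\fl_{>0}$, $(\fm_r)_{r/2}$, and so on for its subspaces with the indicated values and degrees in $s$.
\item Choose a Borel subalgebra $\fb_0$ of $\fl_0=\fl^\theta$, with unipotent radical $\fn_0$. The constant term of $(A,[x,y])$ is a symplectic form on $(\fm_r)_{r/2}$, invariant under $\fn_0$. By Engel's theorem there is an $\fn_0$-stable Lagrangian subspace $\Lambda_r$. Set
$$
 \fk=\fn_0\oplus\fl_{>0}\oplus\bigoplus_{r>0}\big(\Lambda_r\oplus(\fm_r)_{>r/2}\big),
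$$
and let $\psi(x)$ be the constant term of $(A,x)$.
\item The element $\theta$ is conjugate to $\lambda(\zeta)$, for a cocharacter $\lambda$ with $\lambda/b$ in the closed fundamental alcove. This conjugation, followed by $\Ad_{\lambda(s)}^{-1}$, identifies $\g_\theta$ with $\g((t))$. It takes the part of non-negative degree to a standard parahoric subalgebra. After a conjugation in the Levi factor of the latter, $\fk\subset\mathfrak i^+$.
\end{enumerate}
\end{construct}

\begin{clm}\label{clm:level}
Construction \ref{constr:level} gives a level structure of class $\Theta$.
\end{clm}

\begin{proof}
We work in $\g_\theta$ and omit the factor $\d t/t$. Put $\fm_0=\fl$. We have $[\fm_r,\fm_{r'}]\subset\fm_{r'}$ for $r<r'$, and $[\fm_r,\fm_r]\subset\bigoplus_{r'\leq r}\fm_{r'}$. Hence $\fk$ is a subalgebra. The spaces $\fm_r$ are mutually orthogonal. For $r>0$, the operator $\ad A$ lowers the $s$-adic order on $\fm_r((s))$ by exactly $r$. As $\Lambda_r$ is Lagrangian, it follows that $\psi$ is a character, that
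$$
 \mathcal C=A+\fk^\perp,\qquad
 \fk^\perp=\fb_0\oplus\fl_{>0}\oplus\bigoplus_{r>0}\big(\Lambda_r^\perp\oplus(\fm_r)_{>-r/2}\big),
$$
where $\Lambda_r^\perp\subset(\fm_r)_{-r/2}$, and that $\ad A$ maps the $\fm_r$-part of $\fk$ bijectively to the $\fm_r$-part of $\fk^\perp$.

Let $A+\eta\in\mathcal C$, and let $r>0$ be maximal with $\fm_r\neq0$. Write the $\fm_r$-component of $\eta$ as $[A,x]$, where $x$ is in the $\fm_r$-part of $\fk$ and has order $e$. Conjugation by $\exp(x)$ preserves $\mathcal C$. It removes this component, which has order $e-r$, and creates terms of order at least $e-r/2$. By iteration we remove the $\fm_r$-component altogether. We then repeat the argument in the subalgebra $\bigoplus_{r'<r}\fm_{r'}$. Thus every element of $\mathcal C$ is conjugate under $\exp(\fk)$ to an element of
\begin{equation}\label{eq:Higgs-normal-form}
 A+\fb_0+\fl_{>0}.
\end{equation}
Since $A$ is central in $\fl((s))$, this proves (L1).

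For (L2), let $\varphi$ be regular of class $\Theta$. Choose $y\in A+\h(\mathbf O)$ with the same invariants. It is unique up to the stabilizer $W_\fl$ of $A$. By this uniqueness, the image $c$ of $y-A$ in $\h/W_\fl$ is a $\C[[s]]$-point and satisfies $c(\zeta s)=wc(s)$. The Kostant section of $\fl$ commutes with $\theta$, so it takes $c$ to an element $\eta\in\fl_{\geq0}$. Then $A+\eta$ is regular in $\g$ and has the same invariants as $\varphi$.

The centralizer of a regular element in the adjoint group is connected and commutative. Such a group has trivial first Galois cohomology over $\C((t))$. Therefore $\varphi$ and $A+\eta$ are conjugate over this field. Finally, a conjugation by the connected group with Lie algebra $\fl_0$ moves the constant term of $\eta$ into $\fb_0$.
\end{proof}

For unramified $A$ and $G=\mathrm{PGL}_r$, formula \eqref{eq:Higgs-normal-form} is the local form of \cite{Sz}: a fixed semi-simple irregular part, and a residue compatible with a full flag.

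\subsection{The centre at the critical level}

Let $\gh=\g[t,t^{-1}]\oplus R_0K$ be the affine algebra with cocycle
$$
 (xt^i,yt^j)\mapsto-\tfrac12\, i\,\delta_{i,-j}(x,y).
$$
Unless stated otherwise, $K$ acts on modules by $1$, and each vector is killed by $t^N\g[t]$ for some $N$. Write $x_i=xt^i$. The vacuum module $V=U(t^{-1}\g[t^{-1}])$ is a vertex algebra with translation operator $\partial$. Its fields are determined by
\begin{equation}\label{eq:fields}
 Y(x_{-i}u,z)=\partial_z^{(i-1)}x_+(z)\,Y(u,z)+Y(u,z)\,\partial_z^{(i-1)}x_-(z),\qquad i\geq 1.
\end{equation}
Here $x_+$ and $x_-$ are the regular and polar parts of $\sum_ix_iz^{-i-1}$, and $\partial_z^{(i)}$ is the divided derivative. These formulas make sense over $R_0$.

The triangular decomposition gives the Harish-Chandra projection
$$
 \HC:V\to\Sym(t^{-1}\h[t^{-1}]).
$$
The target is a differential ring, with $\partial h_{-i}=ih_{-i-1}$. Let $\chi$ be the point of $\h$ over this ring defined by $(\chi,h)=h_{-1}$. A unique unipotent gauge transformation takes $\partial+f+\chi$ to the form $\partial+f+\sum\mu_j(\chi)e_j$. The map $\chi\mapsto\mu(\chi)$ is the Miura transformation.

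We use the theorem of Feigin and Frenkel in the following form; see \cite{FF}, \cite[Chapters 4 and 8]{Fr} and \cite[Chapter 13]{Mol}.

\begin{thm}[Feigin--Frenkel]\label{thm:FF}
Over $\Q$, the centre $V^{\g[t]}$ is a ring of differential polynomials in vectors $S_1,\ldots,S_\ell$. The restriction of $\HC$ to the centre is a homomorphism of differential rings, and $\HC(S_j)=\mu_j(\chi)$. The assignment $v_j(z)\mapsto S_j(z)=Y(S_j,z)$ identifies the functions on opers on the punctured disc with the centre of the completed enveloping algebra.
\end{thm}

Reversing the order of the triangular decomposition replaces $\chi$ by $-\chi$. We choose the order which gives the sign above. We enlarge $m$ so that the $S_j$ and the Miura gauge transformation are defined over $R_0$.

On a vector killed by $t^N\g[t]$, with $N\geq1$, the series $S_j(z)$ has a pole of order at most $d_jN$ \cite{BD}, \cite{FFT}. Given a level structure, put
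$$
 M_\psi=\operatorname{Ind}_{\fk\oplus\C K}^{\g((t))\oplus\C K}\psi .
$$
If $t^N\g[[t]]\subset\ker\psi$, then the centre acts on $M_\psi$ through $\C[\Op^N]$. We denote by $I_\psi\subset\C[\Op^N]$ the annihilator of $M_\psi$.

\section{The correspondence in positive characteristic}\label{sec:char-p}

In this section $k$ has sufficiently large characteristic $p$.

Consider a differential $k$-algebra with $\partial^p=0$, and a point $Q$ of $\gv$ over it. The operator $(\partial+\ad Q)^p$ is a linear derivation of $\gv$, so it equals $\ad\Psi$ for a unique $\Psi$. The element $\Psi$ is the $p$-curvature. It is horizontal, and gauge transformations act on it by conjugation. For the oper \eqref{eq:oper} we put $\Psi_j(v)=P_j(\Psi)$. This is a differential polynomial in $v$ with coefficients in $\F_p$.

For $v\in k((t))^\ell$, the series $\Psi_j(v)$ has zero derivative. We may therefore define $a(v)\in k((t))^\ell$ by
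$$
 a_j(v)^p=\Psi_j(v).
$$

\begin{clm}\label{clm:leading}
Give $v_i$ weight $d_i$ and $\partial$ weight $1$. Then $\Psi_j$ is homogeneous of weight $pd_j$, and
$$
 \Psi_j(v)=v_j^p+\text{terms containing a derivative}.
$$
For $N\geq1$ we have $a(v)\in B^N$ if and only if $v\in\Op^N$.
\end{clm}

\begin{proof}
Homogeneity follows by rescaling $\partial$ and conjugating by the principal cocharacter. The part without derivatives is $P_j(Q^{[p]})=P_j(Q)^p=v_j^p$, where $Q=f+\sum v_ie_i$.

If $v\in\Op^N$, then every term of $\Psi_j(v)$ has a pole of order at most $pd_jN$. Otherwise let $\nu>N$ be the maximum of $-\operatorname{ord}(v_i)/d_i$, attained at $i=j$. Then $v_j^p$ has a pole of order $pd_j\nu$. Every other term has a smaller pole, because $\nu>1$.
\end{proof}

By Jacobson's theorem, $\gh_k$ is a restricted Lie algebra with
$$
 (e_\alpha t^i)^{[p]}=0,\qquad(h_\alpha t^i)^{[p]}=h_\alpha t^{pi},\qquad K^{[p]}=K.
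$$
The map $\xi(x)=x^p-x^{[p]}$ is $p$-semilinear and takes values in the centre of the enveloping algebra. The element $\xi(K)$ acts by zero whenever $K$ acts by an element of $\F_p$. This $p$-centre is studied in \cite{AW}, \cite{ATV}.

Let $\Gamma$ be the group of automorphisms of $\gh_k$ generated by the elements $\exp(c\ad e_\alpha t^i)$ with $c\in k$ and $i\geq0$. It also acts on $V_k$.

\begin{clm}\label{clm:equivariance}
The map $\xi$ is $\Gamma$-equivariant, and $\HC$ is injective on $V_k^\Gamma$.
\end{clm}

\begin{proof}
Let $\gamma=\exp(c\ad e_\alpha t^i)$. The difference $\gamma(x^{[p]})-(\gamma x)^{[p]}$ is central in $\gh_k$, hence a multiple of $K$. It is $p$-semilinear in $x$, polynomial in $c$, and zero for $c=0$. By the root and degree gradings, it vanishes on every Chevalley basis element except possibly $x=e_{-\alpha}t^{-i}$. But this element and $e_\alpha t^i$ generate a restricted subalgebra $\mathfrak{sl}_2$. It is stable under $\gamma$ and does not contain $K$, so the difference vanishes in this case too.

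The Poincar\'e--Birkhoff--Witt symbol of a non-zero vector of $V_k^\Gamma$ is a non-zero $\Gamma$-invariant polynomial function on $\g[[t]]$. On any finite jet space, every jet with regular semi-simple constant term is conjugate under $\Gamma$ into $\h[[t]]$. So the symbol has non-zero restriction to $\h[[t]]$. This restriction is the top degree part of the image of the vector under $\HC$.
\end{proof}

Let $x$ run through the Chevalley basis of $\g$, and let $x^*$ be the dual basis. Put
$$
 \xi(z)=\sum_x\sum_{i\in\Z}x^*\,\xi(xt^i)\,z^{-p(i+1)} .
$$

\begin{prop}\label{prop:identity}
On every $\gh_k$-module we have
\begin{equation}\label{eq:identity}
 \Psi_j(S_1(z),\ldots,S_\ell(z))=P_j(\xi(z)).
\end{equation}
\end{prop}

Thus, if the $S_j(z)$ act by an oper $v$ and each $\xi(x)$ acts by $\langle\varphi,x\rangle^p$, then $a(v)$ is the tuple of invariants of the Higgs field $\varphi$.

\begin{proof}
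Consider the two vectors
$$
 \Psi_j(S_1,\ldots,S_\ell),\qquad \Pi_j=P_j\Big(\sum_xx^*\xi(xt^{-1})\Big)
$$
of $V_k$. The first is the reduction of a central vector defined over $R_0$, so it is $\Gamma$-invariant. The second is $\Gamma$-invariant by Claim \ref{clm:equivariance}, because $P_j$ is invariant and $\xi(\g[t])$ kills the vacuum.

We compute their projections. For $h$ in the coroot lattice, Wilson's theorem gives
$$
 \xi(ht^{-1})=h_{-1}^p-h_{-p}=h_{-1}^p+\partial^{p-1}h_{-1}.
$$
Any monomial containing the central factor $(e_\alpha t^{-1})^p$ is killed by $\HC$. Hence
$$
 \HC(\Pi_j)=P_j(\chi^{[p]}+\partial^{p-1}\chi).
$$
By Theorem \ref{thm:FF}, the projection of the first vector is $\Psi_j(\mu(\chi))$. This is the value of $P_j$ on the $p$-curvature of $\partial+f+\chi$. The latter connection is triangular, and the diagonal part of its $p$-curvature is $\chi^{[p]}+\partial^{p-1}\chi$. So the projections agree, and by Claim \ref{clm:equivariance} the two vectors are equal.

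It remains to compute their fields. The field of the first vector is the left side of \eqref{eq:identity}, by reduction from characteristic $0$. For a Chevalley basis element $x$, formula \eqref{eq:fields} gives
$$
 Y(x_{-1}^pu,z)=x_+(z)^pY(u,z)+Y(u,z)x_-(z)^p .
$$
The coefficients of $x_+(z)$ commute with one another, and so do those of $x_-(z)$. Moreover
$$
 \partial_z^{(p-1)}\sum_ih_iz^{-i-1}=\sum_ih_{pi}z^{-p(i+1)}.
$$
Together these give
$$
 Y(\xi(xt^{-1})u,z)=\sum_i\xi(xt^i)z^{-p(i+1)}\,Y(u,z).
$$
Therefore $Y(\Pi_j,z)=P_j(\xi(z))$.
\end{proof}

\section{The correspondence in characteristic zero}\label{sec:char-0}

Fix a non-principal ultrafilter on the set of primes. ``For almost all $p$'' will refer to this ultrafilter. If $k_p$ is an algebraically closed field of characteristic $p$ for each $p$, then the ultraproduct $\mathbf k$ of the $k_p$ is algebraically closed of characteristic $0$. We call the class of a sequence its \emph{limit}. Limits of Laurent series with bounded pole order are taken coefficient by coefficient. By {\L}o\'s's theorem, a constructible condition on finitely many elements holds in the limit if and only if it holds for almost all $p$.

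The ultraproduct of the fields $\Fbar_p$ is isomorphic to $\C$, and we fix an isomorphism. The inclusion of any finitely generated subring $R\subset\C$ is then the limit of homomorphisms $R\to\Fbar_p$. An object defined over such a ring thus has a reduction for almost all $p$, which we mark by a subscript $p$.

\begin{prop}\label{prop:limit}
Let $v^{(p)}\in\Op^N(k_p)$ have limit $v\in\Op^N(\mathbf k)$. Then the limit of $a(v^{(p)})$ has the same irregular class as $v$.
\end{prop}

\begin{proof}
The limit exists by Claim \ref{clm:leading}. Choose a Laurent polynomial gauge transformation taking $v$ to the form \eqref{eq:normal-form}. Represent it and the type $A$ by sequences. Having the form \eqref{eq:normal-form} is a condition on finitely many coefficients, so $v^{(p)}$ has type $A_p$ for almost all $p$. By Claim \ref{clm:splitting} it is equivalent to
$$
 \d+(A_p+C_p)\frac{\d t}{t},\qquad C_p\in\check\fl[[s]].
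$$

Let $\delta=t\partial_t$. On $k_p((s))$ we have $\delta^p=\delta$. If $p$ exceeds the pole order of $A_p$ in $s$, then $\delta^{p-1}A_p=A_p$. The element $A_p$ and its derivatives are central in $\check\fl((s))$. Hence Jacobson's formula gives
$$
 (\delta+A_p+C_p)^p-(\delta+A_p+C_p)=A_p^{[p]}+C_p',\qquad C'_p\in\check\fl[[s]].
$$
The left side is the $p$-curvature evaluated on $t\partial_t$, which is conjugate to $t^p\Psi$. The right side has the same invariants as an element of $A_p^{[p]}+\h(\mathbf O)$. Taking $p$-th roots of coordinates, we see that $a(v^{(p)})$ has type $A_p$. By Claim \ref{clm:equations}, its limit has type $A$.
\end{proof}

\begin{clm}\label{clm:closed}
Let $\Theta=WA$ be an irregular class over $\C$. For almost all $p$, the reduction of $\Op^N_\Theta$ consists of the $v\in\Op^N(\Fbar_p)$ such that $a(v)$ has type $A_p$. The set $\Op^N_\Theta$ is Zariski closed.
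\end{clm}

\begin{proof}
The reduction makes sense by Claim \ref{clm:constructible}. If the first statement were false, there would be a counterexample $v^{(p)}$ for almost all $p$. The limit would contradict Proposition \ref{prop:limit}.

The reductions are therefore closed, by Claim \ref{clm:equations}: the $p$-th power of a polynomial in the coefficients of $a(v)$ is a polynomial in those of $v$. If $\Op_\Theta^N$ were not closed, some irreducible curve in a finite jet space would have its generic point in this set and some other point outside it. The same would then hold for almost all reductions.
\end{proof}

\begin{prop}\label{prop:upper}
Suppose that $(\fk,\psi)$ satisfies {\rm(L1)}. Then $I_\psi$ is a prime ideal, and its zero set is contained in $\Op^N_\Theta$.
\end{prop}

\begin{proof}
The pair $(\fk,\psi)$ is determined by linear data in $\g[t]/t^N$, so it has reductions. Let $M_p$ be the corresponding induced module over $\Fbar_p$, and $I_p\subset\Fbar_p[\Op^N]$ its annihilator.

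The associated graded of $M_\psi$ is the integral domain $\Sym(\g((t))/\fk)$. A non-zero endomorphism of $M_\psi$ multiplies symbols by the symbol of the image of the generator, so it is injective. Hence $I_\psi$ is prime, and so is $I_p$ for the same reason. Applying a central element to the generator is a finite computation in a Poincar\'e--Birkhoff--Witt basis. Therefore
\begin{equation}\label{eq:ideal-limit}
 F\in I_\psi\quad\Longleftrightarrow\quad F_p\in I_p\text{ for almost all }p.
\end{equation}

The principal grading shows that for large $p$
\begin{equation}\label{eq:p-power}
 x^{[p]}\in t^N\g[[t]]\qquad\text{for all }x\in\mathfrak i^+.
\end{equation}
So $\xi(x)$ acts on $M_p$ by $\psi_p(x)^p$ for $x\in\fk_p$. Consequently $\langle\cdot,x\rangle\mapsto\xi(x)$ defines a $p$-semilinear ring homomorphism from the polynomial functions on $\mathcal C_p$ to the endomorphisms of $M_p$. By Proposition \ref{prop:identity}, it sends the coefficient of $t^i$ in $P_j(\varphi)$ to the coefficient of $z^{pi}$ in $\Psi_j(S(z))$.

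By (L1), the finitely many equations of Claim \ref{clm:equations} vanish identically on $\mathcal C$. So they vanish on $\mathcal C_p$ for almost all $p$. Let $v^{(p)}\in\Op^N(k_p)$ be a geometric generic point of the zero set of $I_p$. The previous paragraph shows that $a(v^{(p)})$ satisfies these equations, so it has type $A_p$.

By Proposition \ref{prop:limit}, the limit $v$ of the $v^{(p)}$ has class $\Theta$. By \eqref{eq:ideal-limit}, it is a geometric generic point of the zero set of $I_\psi$. Since $\Op^N_\Theta$ is closed, it contains the whole zero set.
\end{proof}

\section{The spectrum}\label{sec:spectrum}

Fix a curve $X$, a divisor $D=p_1+\cdots+p_n$ with $n\geq1$, and algebraic local coordinates at the $p_i$. Fix a level structure $(\fk_i,\psi_i)$ of class $\Theta_i$ at each $p_i$. We consider integers $N$ such that $t^N\g[[t]]\subset\ker\psi_i$ for all $i$.

\subsection{The classical system}

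Let $\Bun^N$ be the stack of $G$-bundles on $X$ trivialized over $ND$. Its cotangent vectors are the Higgs fields with poles bounded by $ND$. The Lie algebras $\fk_i$ act by changing the trivialization. The Hamiltonian reduction of $T^*\Bun^N$ at $(\psi_i)$ parametrizes Higgs bundles whose expansion at $p_i$ lies in $\mathcal C_i$. This is the irregular Hitchin system. Put
$$
 B^N(X)=\bigoplus_jH^0\big(X,K_X(ND)^{\otimes d_j}\big),
$$
and let $B_\Theta(X)$ be the closed subset of elements of class $\Theta_i$ at $p_i$ for all $i$. By (L1), the Hitchin map of the reduced space takes values in $B_\Theta(X)$.

For any $N_0\geq1$, the Kostant section of $\g$ gives the Hitchin section $a\mapsto\kappa(a)$ over $B^{N_0}(X)$. Here $\kappa(a)$ is a regular Higgs field with invariants $a$, depending polynomially on $a$. The underlying bundle $E_0$ is independent of $a$: it is induced from $K_X(N_0D)$ by the principal cocharacter. If $a\in B_\Theta(X)$, then by (L2) we can modify $E_0$ at the $p_i$ so that the expansions of $\kappa(a)$ lie in the $\mathcal C_i$. Hence $B_\Theta(X)$ is exactly the image of the Hitchin map.

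\subsection{The quantum system}

Let $\Op^N(X)$ be the space of opers on $X\setminus D$ whose restriction to each punctured disc lies in $\Op^N$. It is an affine space modelled on $B^N(X)$. Let $\Op_\Theta(X)$ be the set of opers on $X\setminus D$ of class $\Theta_i$ at $p_i$ for all $i$.

We recall the localization construction of Beilinson and Drinfeld \cite{BD}; for level structures see \cite{FBZ}, \cite{FFT}, \cite{Zhu}. Let $\omega$ be the line bundle $\det R\Gamma(X,\ad E)$ on $\Bun^N$, and $\D$ the sheaf of differential operators twisted by $\omega^{1/2}$. We use only the open part of $\Bun^N$ defined by $H^0(X,\mathcal End(\ad E)(-ND))=0$. There the objects have no automorphisms, so it is a smooth algebraic space.

Let $U$ be an affine \'etale chart with \'etale coordinates $u_1,\ldots,u_q$ and a trivialization of $\omega$. Let $\pi:\widehat U\to U$ be the torsor of formal trivializations at the $p_i$ extending the given ones. At each $p_i$ the loop group acts on bundles with formal trivializations, and a central extension acts on $\omega$. As a result, the pull-back $\pi^*\mathcal N$ of any $\D_U$-module is a module over $n$ commuting copies of $\gh$. It has the following properties.
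\begin{enumerate}
\item[(Q1)] The subspace $1\otimes\mathcal N$ is killed by $t^N\g[[t]]$. An element $x\in\g[[t]]$ acts on it through a first order operator in $\D_U$, which we also denote by $x$.
\item[(Q2)] There is a homomorphism $H:\C[\Op^N(X)]\to\Gamma(\D)$, independent of $\mathcal N$, such that the coefficients of $S_j(z)$ at $p_i$ act on $1\otimes\mathcal N$ by the images under $H$ of the Laurent coefficients of $v_j$ at $p_i$.
\end{enumerate}
The operators in (Q2) are the quantum Hamiltonians. They commute with the operators in (Q1). For $\sigma\in\Op^N(X)$, let $\mathcal S_\sigma$ be the quotient of $\D$ by the left ideal generated by
\begin{equation}\label{eq:system}
 x-\psi_i(x)\quad(x\in\fk_i,\ 1\leq i\leq n),\qquad H(F)-F(\sigma)\quad(F\in\C[\Op^N(X)]).
\end{equation}
The first equations quantize the Hamiltonian reduction, and the second are the eigenvalue equations. We say that $\sigma$ belongs to the \emph{spectrum} if $\mathcal S_\sigma\neq0$ for some $N$.

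The curve, the chart and the finitely many generators of the image of $H$ are defined over a finitely generated ring $R\subset\C$. We may assume that $U$ is smooth over $R$. The loop group and its action on the determinant bundle are defined over $R$ as well. Since $\pi^*\D_U$ is flat over $R$, the identities (Q1) and (Q2) for $\mathcal N=\D_U$ hold over $R$. They therefore hold for all modules over almost all reductions of $\D_U$.

\begin{clm}\label{clm:p-centre}
Over $\Fbar_p$, the element $\xi(x)$ acts on $\pi^*\mathcal N$ by
$$
 \sum_{l=1}^q x(u_l)^p\otimes\partial_{u_l}^p ,
$$
where $x$ is applied to $u_l$ as a vector field on $\widehat U$.
\end{clm}

\begin{proof}
By semilinearity we may take $x$ to be a Chevalley basis element times a power of $t$. If $x$ acts on sections of $\omega$ by $x+f_x$, then it acts on $\pi^*\mathcal N$ by $\nabla_x+\frac12f_x$, where $\nabla$ is the pull-back connection. Since $\frac12\in\F_p$, Jacobson's formula shows that $\xi(x)$ acts by
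$$
 \big(\nabla_x^p-\nabla_{x^{[p]}}\big)+\tfrac12\big(f_x^p+x^{p-1}(f_x)-f_{x^{[p]}}\big).
$$
The first bracket is the $p$-curvature of a pull-back, which is the stated sum. The second bracket is the action of $\xi(x)$ on $\omega$.

For $x=e_\alpha t^i$ the second bracket vanishes, because the root subgroup is an additive group whose action lifts to $\omega$. Conjugating $e_{-\alpha}t^i$ by $\exp(e_\alpha)$ and using Claim \ref{clm:equivariance}, we see that it vanishes for $x=h_\alpha t^i$ too.
\end{proof}

The algebra $\D_U$ over $\Fbar_p$ is free of finite rank over its centre
$$
 Z_U=\O(U)^p[\partial_{u_1}^p,\ldots,\partial_{u_q}^p].
$$
We identify $Z_U$ with the ring of $p$-th powers of functions on $T^*U$. A Higgs field $\varphi$, viewed as a covector, takes the value $\langle\varphi,x\rangle$ on the vector field $x$. So Claim \ref{clm:p-centre} says that $\xi(x)$ acts as the function $\langle\varphi,x\rangle^p$.

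The $p$-curvature is independent of coordinates. Hence $a$ defines a map from $\Op^N(X_p)$ to $B^N(X_p)$, and for every polynomial function $F$ on $B^N(X_p)$ the function $F(a(\cdot))^p$ is polynomial. Write $P(\varphi)=(P_j(\varphi))_j$ for the Hitchin map. Proposition \ref{prop:identity}, (Q2) and Claim \ref{clm:p-centre} give
\begin{equation}\label{eq:global-identity}
 H\big(F(a(\cdot))^p\big)=F(P(\varphi))^p\in Z_U .
\end{equation}

\begin{thm}\label{thm:global}
The spectrum is equal to $\Op_\Theta(X)$. This is an affine algebraic set of the same dimension as $B_\Theta(X)$. In particular, one of the two sets is empty if and only if the other is.
\end{thm}

\begin{proof}
We first show that the spectrum is contained in $\Op_\Theta(X)$. The vector $1\otimes1\in\pi^*\mathcal S_\sigma$ is an eigenvector for $\fk_i$ with character $\psi_i$. So it generates a quotient of $M_{\psi_i}$ and is killed by $I_{\psi_i}$. On the other hand, by (Q2) the centre at $p_i$ acts on it by evaluation at $\sigma$. Since $\pi$ is faithfully flat, we obtain
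\begin{equation}\label{eq:support}
 \mathcal S_\sigma\neq0\quad\Longrightarrow\quad I_{\psi_i}\text{ vanishes at the expansion of }\sigma\text{ at }p_i.
\end{equation}
The inclusion now follows from Proposition \ref{prop:upper}.

Conversely, let $\sigma\in\Op_\Theta(X)$, and choose $N_0\geq1$ with $\sigma\in\Op^{N_0}(X)$. Put $a_p=a(\sigma_p)$, and let $a_\infty\in B^{N_0}(X)$ be the limit of the $a_p$. By Proposition \ref{prop:limit} we have $a_\infty\in B_\Theta(X)$. By (L2) there is a modification $E$ of $E_0$ at the $p_i$, with formal trivializations, in which the expansions of $\kappa(a_\infty)$ lie in the $\mathcal C_i$. As $\mathcal C_i$ is $t$-adically open, the modification can be given by Laurent polynomial loops. Thus $E$ and its trivializations have reductions, and
\begin{equation}\label{eq:in-coset}
 \kappa(a_p)\in\mathcal C_{i,p}\qquad\text{for all $i$ and almost all }p.
\end{equation}

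Choose $N\geq N_0$ so large that $E$ lies in the open part of $\Bun^N$ considered above, and that all $\kappa(a)$ with $a\in B^{N_0}(X)$ have poles bounded by $ND$ on $E$. Take a chart $U$ through $E$. We will show that for almost all $p$, the reduction of the system \eqref{eq:system} has a non-zero solution in some $\D_U$-module. This implies $\mathcal S_\sigma\neq0$, because an expression for $1$ as an element of the left ideal would survive reduction.

So we work over $\Fbar_p$. Let $Z_0$ be the ring of $p$-th powers of functions on $B^{N_0}(X_p)$. The map $a\mapsto(E,\kappa(a))\in T^*U$ gives a homomorphism $Z_U\to Z_0$. Put
$$
 \mathcal N=\D_U\otimes_{Z_U}Z_0 .
$$
This is a non-zero free $Z_0$-module of finite rank. The functions on $\Op^N(X_p)$ act on it through $H$. By \eqref{eq:global-identity}, the function $F(a(\cdot))^p$ acts as the restriction of $F^p$ to $B^{N_0}(X_p)$.

It follows that $\mathcal N$ is a coherent sheaf on $\Op^N(X_p)$, and that $a$ maps its support onto $B^{N_0}(X_p)$. By Claim \ref{clm:leading}, the support is a closed subset of $\Op^{N_0}(X_p)$. This affine space has the same dimension as $B^{N_0}(X_p)$, so the support is all of it. In particular the support contains $\sigma_p$.

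Let $\mathcal N'$ be the fibre of the $Z_0$-module $\mathcal N$ at $a_p$. It is a finite-dimensional $\D_U$-module. By Nakayama's lemma its support still contains $\sigma_p$. Hence the subspace $\mathcal N''\subset\mathcal N'$ on which every $H(F)$ acts by $F(\sigma_p)$ is non-zero. It is stable under the $\fk_{i,p}$. For $x\in\fk_{i,p}$, formulas \eqref{eq:p-power} and \eqref{eq:in-coset} and Claim \ref{clm:p-centre} show that on $\mathcal N'$
$$
 (x-\psi_{i,p}(x))^p=\xi(x)-\langle\kappa(a_p),x\rangle^p=0 .
$$
The operators $x-\psi_{i,p}(x)$ thus span a Lie algebra of nilpotent endomorphisms of $\mathcal N''$. By Engel's theorem they have a common non-zero null vector. This is the required solution.

It remains to compare dimensions. By Proposition \ref{prop:limit} and Claim \ref{clm:leading}, there is an $N$ such that $B_\Theta(X)\subset B^N(X)$ and $\Op_\Theta(X)\subset\Op^N(X)$. Both subsets are closed. Choose an origin in $\Op^N(X_p)$, and give weight $d_j$ to the linear coordinates on the $j$-th summand of $B^N(X_p)$. By Claim \ref{clm:leading}, the $p$-th power of each coordinate of $a(v)$ is the $p$-th power of the same coordinate of $v$, plus terms of lower weight. So the composite of $a$ with Frobenius is a finite surjective morphism. By Claim \ref{clm:closed}, for almost all $p$ the preimage under $a$ of the reduction of $B_\Theta(X)$ is the reduction of $\Op_\Theta(X)$. The dimensions therefore agree.
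\end{proof}

\subsection{The local annihilator}

The global theorem gives the converse of Proposition \ref{prop:upper}.

\begin{thm}\label{thm:local}
For every level structure $(\fk,\psi)$ of class $\Theta$, the annihilator $I_\psi$ is the ideal of all functions vanishing on $\Op^N_\Theta$. In particular $\Op^N_\Theta$ is irreducible.
\end{thm}

\begin{proof}
By Proposition \ref{prop:upper}, it suffices to show that every $F\in I_\psi$ vanishes at every complex point $v$ of $\Op^N_\Theta$. Truncate the series $v_j$ at a high order. This changes neither $F(v)$ nor, by Claim \ref{clm:constructible}, the class of $v$. We may thus assume that $v$ is the expansion at $0$ of an oper $\sigma$ on $\mathbf P^1\setminus\{0,\infty\}$.

Take the given level structure at $0$. At $\infty$ take the level structure provided by Claim \ref{clm:level} for the class of $\sigma$ there. By Theorem \ref{thm:global}, the oper $\sigma$ belongs to the spectrum. Then $F(v)=0$ by \eqref{eq:support}.
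\end{proof}

Claim \ref{clm:level} and Theorems \ref{thm:global} and \ref{thm:local} together prove Theorem \ref{thm:main}.

\begin{rk}\label{rk:final}
\begin{enumerate}
\item Suppose that in Construction \ref{constr:level} we have $\fl=\h$, and that $w$ fixes no non-zero vector of $\h$. The $\check G$-connections of class $\Theta$ are classified by their formal monodromy, which lies in the coset of the maximal torus defined by $w$ and is taken up to conjugation by the torus \cite{BV}, \cite{BY}. As $1-w$ is surjective on the torus, there is only one such connection. Theorem \ref{thm:local} then determines the full Langlands parameter of $M_\psi$, whatever the number of slopes. The case of one slope is the one treated in \cite{Yi}.
\item In general the Cartan subalgebra of $\fb_0$ acts on $M_\psi$ by endomorphisms. Fixing a character of it corresponds to fixing the residues, that is, to choosing a symplectic leaf. We have not computed the formal monodromy in terms of this character.
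\end{enumerate}
\end{rk}

\begin{thebibliography}{99}

\bibitem{ATV} T. Arakawa, L. Topley, J. Villarreal, \emph{The centre of the modular affine vertex algebra}, preprint, 2023.

\bibitem{AW} T. Arakawa, W. Wang, \emph{Modular affine vertex algebras and baby Wakimoto modules}, Proc. Sympos. Pure Math. 92, Amer. Math. Soc., 2016.

\bibitem{BV} D. Babbitt, V. S. Varadarajan, \emph{Formal reduction theory of meromorphic differential equations: a group theoretic view}, Pacific J. Math. 109 (1983).

\bibitem{BNR} A. Beauville, M. S. Narasimhan, S. Ramanan, \emph{Spectral curves and the generalised theta divisor}, J. Reine Angew. Math. 398 (1989).

\bibitem{BD} A. Beilinson, V. Drinfeld, \emph{Quantization of Hitchin's integrable system and Hecke eigensheaves}, manuscript.

\bibitem{BB} R. Bezrukavnikov, A. Braverman, \emph{Geometric Langlands correspondence for $\D$-modules in prime characteristic: the $GL(n)$ case}, Pure Appl. Math. Q. 3 (2007).

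\bibitem{BT} R. Bezrukavnikov, R. Travkin, \emph{Quantization of Hitchin integrable system via positive characteristic}, arXiv:1603.01327.

\bibitem{BY} P. Boalch, D. Yamakawa, \emph{Twisted wild character varieties}, arXiv:1512.08091.

\bibitem{CK} T.-H. Chen, M. Kamgarpour, \emph{Preservation of depth in the local geometric Langlands correspondence}, Trans. Amer. Math. Soc. 369 (2017).

\bibitem{CY} T.-H. Chen, L. Yi, \emph{Geometric Langlands for irregular theta connections and epipelagic representations}, preprint, 2024.

\bibitem{DDP} D.-E. Diaconescu, R. Donagi, T. Pantev, \emph{BPS states, torus links and wild character varieties}, arXiv:1704.07412.

\bibitem{FF} B. Feigin, E. Frenkel, \emph{Affine Kac--Moody algebras at the critical level and Gelfand--Dikii algebras}, Internat. J. Modern Phys. A 7, Suppl. 1A (1992).

\bibitem{FFT} B. Feigin, E. Frenkel, V. Toledano Laredo, \emph{Gaudin models with irregular singularities}, Adv. Math. 223 (2010).

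\bibitem{Fr} E. Frenkel, \emph{Langlands correspondence for loop groups}, Cambridge University Press, 2007.

\bibitem{FBZ} E. Frenkel, D. Ben-Zvi, \emph{Vertex algebras and algebraic curves}, 2nd ed., Amer. Math. Soc., 2004.

\bibitem{Kon} M. Kontsevich, \emph{Holonomic $\D$-modules and positive characteristic}, Jpn. J. Math. 4 (2009).

\bibitem{KS} M. Kontsevich, Y. Soibelman, \emph{Wall-crossing structures in Donaldson--Thomas invariants, integrable systems and mirror symmetry}, arXiv:1303.3253.

\bibitem{LL} J. C. Lee, S. Lee, \emph{Relative spectral correspondence for parabolic Higgs bundles and Deligne--Simpson problem}, arXiv:2509.08527.

\bibitem{Mol} A. Molev, \emph{Sugawara operators for classical Lie algebras}, Amer. Math. Soc., 2018.

\bibitem{Spr} T. A. Springer, \emph{Linear algebraic groups}, 2nd ed., Birkh\"auser, 1998.

\bibitem{Sz} Sz. Szab\'o, \emph{The birational geometry of irregular Higgs bundles}, arXiv:1502.02003.

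\bibitem{Yi} L. Yi, \emph{An explicit local geometric Langlands for supercuspidal representations: the toral case}, preprint, 2025.

\bibitem{Yu} J.-K. Yu, \emph{Construction of tame supercuspidal representations}, J. Amer. Math. Soc. 14 (2001).

\bibitem{Zhu} X. Zhu, \emph{Frenkel--Gross' irregular connection and Heinloth--Ng\^o--Yun's are the same}, Selecta Math. 23 (2017).

\end{thebibliography}

\end{document}
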